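\documentclass[a4paper, 11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\title[Surjective word maps]{Every nontrivial word is surjective on infinitely many compact orthogonal and symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\emph{Mathematics Subject Classification} (2020). 20F70, 22C05, 20G15}
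\keywords{Word map, compact Lie group, Fox derivative, Larsen's conjecture.}

\begin{document}

\begin{abstract}
Let $w$ be a nontrivial element of a free group and let $M$ be the largest power of $2$ not exceeding its length. We show that $w$ is surjective on the compact groups $\Sp(n)$, $\SO(2n)$, and $\SO(2n+1)$ whenever $n$ is a sufficiently large multiple of $M$. In particular, every nontrivial word is surjective on infinitely many compact simple Lie groups, which is a weak form of Larsen's conjecture. We also show that $w$ is surjective on the finitary groups $\SU(\infty)$, $\SO(\infty)$, and $\Sp(\infty)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group on $x_1,\ldots,x_k$. Its elements are called \emph{words}, and the \emph{length} of a word is the number of letters in its reduced form. The \emph{image} of $w\in F$ in a group $G$ is
\[
w(G)=\{w(g_1,\ldots,g_k)\mid g_1,\ldots,g_k\in G\},
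\]
and $w$ is \emph{surjective} on $G$ if $w(G)=G$. We write $[u,v]=uvu^{-1}v^{-1}$, and $H'$ stands for the commutator subgroup of a group $H$. Simple Lie groups and simple algebraic groups are assumed to be connected and may have a finite center.

Every word outside $F'$ is surjective on every compact simple Lie group, because such a group is a union of tori. The same is true of $[x_1,x_2]$ by a theorem of Got\^o \cite{Go}. On the other hand, Thom \cite{Th} showed that a given compact Lie group admits nontrivial words whose images lie in an arbitrarily small neighborhood of the identity. In 2008, Larsen asked what happens if the word is fixed and the group grows. His question is recorded in \cite{ET} for $\SU(n)$, and in \cite{GKP,ST} as the conjecture that a nontrivial word is surjective on all compact simple Lie groups of large enough rank. In its weak form, the problem is whether every nontrivial word is surjective on infinitely many of these groups.

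Elkasapy and Thom \cite{ET} solved the weak problem for words in two variables that lie outside $F''$: such a word is surjective on $\SU(n)$ if the least prime factor of $n$ is large. They point out that their method cannot reach $F''$. For an arbitrary nontrivial word, Hui, Larsen, and Shalev \cite{HLS} proved that every element of a classical compact group of large rank is a product of two values, and Schneider and Thom \cite{ST} proved that $w(\U(n))$ becomes dense in the normalized rank metric as $n\to\infty$. The survey \cite{GKP} describes further results. To our knowledge, it has not been shown that every nontrivial word is surjective on even one compact simple Lie group.

A related problem for algebras was solved by Vitas \cite{Vi}: over an infinite field, a nonzero multilinear polynomial attains all trace zero $d\times d$ matrices once it is evaluated on sufficiently large matrices. We carry the idea of his proof over to groups. The outcome is the following theorem, which gives surjectivity for a set of ranks of positive density.

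\begin{theorem}\label{t1}
Let $w$ be a nontrivial word and let $M$ be the largest power of $2$ not exceeding its length. Then $w$ is surjective on $\Sp(n)$, $\SO(2n)$, and $\SO(2n+1)$ for every sufficiently large $n$ divisible by $M$.
\end{theorem}

Here $\Sp(n)$ is the compact symplectic group of rank $n$. The theorem also holds for the spin groups, and $M$ can often be lowered (Theorem \ref{mt}). For instance, the word $[[x_1,x_2],[x_1^2,x_2^2]]$, singled out in \cite{ET} as a first case beyond the method used there, is surjective on $\Sp(n)$ and $\SO(2n+1)$ for all large $n$ divisible by $4$.

An elementary example explains why the statement involves divisibility. Let $w=[x_1,x_2x_1^2x_2^{-1}]$, and suppose that $-{\rm I}$ is a value of $w$ in $\GL_{2n}(\C)$. Then $gh=-hg$ for some invertible $g,h$ with $h$ similar to $g^2$. As $g$ is similar to $-g$, each eigenvalue of $h$ has even multiplicity. As $h$ is also similar to $-h$, it follows that $4$ divides $2n$. Thus $w$ is not surjective on $\Sp(n)$ or $\SO(2n)$ for odd $n$, whereas Theorem \ref{mt} shows that it is surjective on $\Sp(n)$ for all large even $n$.

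Embed each classical group into the larger ones of its family by $g\mapsto g\oplus{\rm I}$, and denote the unions by $\SU(\infty)$, $\SO(\infty)$, and $\Sp(\infty)$. The exact counterpart of Vitas's theorem holds in all three families.

\begin{theorem}\label{t2}
Let $w$ be a nontrivial word and let $d\in\N$. There is an $s\geq d$ such that $\SU(d)\subseteq w(\SU(s))$. Moreover, $w$ is surjective on $\SU(\infty)$, $\SO(\infty)$, and $\Sp(\infty)$.
\end{theorem}

We do not know whether every nontrivial word is surjective on $\SU(n)$ for infinitely many $n$. Nor do we know whether the divisibility condition can be dropped for groups with trivial center.

The idea taken from \cite{Vi} is to run an induction over a class of objects larger than the one of interest. In each step one passes to block matrices, in which a permutation of the blocks and new commuting variables isolate an extremal group of terms. Control over the size of the matrices is given up, and an exact conclusion is gained. For us the larger class is the group ring $\Z[F]$, and the block matrices come from induced representations (Lemma \ref{key}). The use of leading terms with respect to characters of finite index subgroups is also reminiscent of Kielak's work \cite{Ki}. Linearizing a word on the normalizer of a torus is Got\^o's method, as developed in \cite{ET,ST}. In \cite{ST} the resulting linear map has a cokernel of small relative dimension. The new point is that the cokernel can be made to vanish when signed permutations are allowed.

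Section \ref{s2} sets up the commuting variables. Section \ref{s3} contains the induction and the proof of Theorem \ref{mt}, which implies Theorem \ref{t1} and also applies to algebraic groups.

\section{Admissible permutation actions}\label{s2}

The \emph{Fox derivatives} $\partial_1,\ldots,\partial_k\colon F\to\Z[F]$ are determined by
\[
\partial_ix_j=\delta_{ij},\qquad \partial_i(uv)=\partial_iu+u\,\partial_iv.
\]
Suppose that $w=z_1\cdots z_L$ is reduced, with $z_\nu\in\{x_1^{\pm1},\ldots,x_k^{\pm1}\}$, and let $w_\nu=z_1\cdots z_\nu$ be its prefixes, with $w_0=1$. Then
\begin{equation}\label{fox}
\partial_iw=\sum_{z_\nu=x_i}w_{\nu-1}-\sum_{z_\nu=x_i^{-1}}w_\nu .
\end{equation}
Let $\ell_i(w)$ be the number of $\nu$ with $z_\nu=x_i^{\pm1}$, and set $\ell(w)=\max_i\ell_i(w)$. This number is at most the length of $w$, and it is at least $2$ if $1\neq w\in F'$.

We need the following classical fact (see \cite{Fox}).

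\begin{lemma}\label{magnus}
Let $H$ be a normal subgroup of $F$ and let $w\in H$. Then $w\in H'$ if and only if all the $\partial_iw$ have zero image in $\Z[F/H]$.
\end{lemma}

\begin{proof}
The Cayley graph of $F/H$ has fundamental group $H$ and first homology group $H/H'$. The word $w$ traces a closed path in it. By \eqref{fox}, the coefficient of $uH$ in the image of $\partial_iw$ is the signed number of times this path traverses the edge labeled $x_i$ that starts at $uH$. A cycle in a graph is homologous to zero exactly when all these numbers vanish.
\end{proof}

A matrix is \emph{monomial} if each row and each column has exactly one nonzero entry. Let $Y$ be a finite nonempty set on which $F$ acts, and let
\[
R=\Z\big[t_{i,y}^{\pm1}\mid 1\leq i\leq k,\ y\in Y\big]
\]
be the ring of Laurent polynomials in commuting variables. On the free $R$-module with basis $(e_y)_{y\in Y}$ we define a representation $\rho_Y$ of $F$ by
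\[
\rho_Y(x_i)e_y=t_{i,y}\,e_{x_iy}.
\]
Every complex representation of $F$ by monomial matrices that permutes the coordinate lines according to $Y$ is obtained from $\rho_Y$ by substituting nonzero numbers for the $t_{i,y}$. Representations of $F$ will always be extended linearly to $\Z[F]$.

\begin{definition}
The $F$-set $Y$ is \emph{admissible} for $w$ if $\rho_Y(w)={\rm I}$ and
\[
\det\rho_Y(\partial_jw)\neq0
\]
for some $j$.
\end{definition}

For example, if $Y$ is a single point, then $R=\Z[F/F']$ and $\rho_Y$ is the quotient map. By Lemma \ref{magnus}, this $Y$ is admissible for $w$ precisely when $w\in F'\setminus F''$. This is the situation treated in \cite{ET}.

The next lemma turns an admissible set into integer matrices. It rests on a degree bound that does not depend on the size of $Y$.

\begin{lemma}\label{subst}
Let $Y$ be admissible for $w$, let $m>\ell(w)/2$ be an integer, and let $V\in\GL_q(\Z)$ satisfy $V^m={\rm I}$. Denote by $E\subseteq\C^q$ the sum of the eigenspaces of $V$ that belong to primitive $m$th roots of unity. Then there are a homomorphism $\theta\colon F\to\GL(\Z^Y\otimes\Z^q)$ and an index $j$ such that:
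\begin{enumerate}
\item[(a)] each $\theta(x_i)$ is a block monomial matrix whose nonzero blocks are powers of $V$;
\item[(b)] $\theta(w)={\rm I}$;
\item[(c)] $\theta(\partial_jw)$ restricts to an invertible operator on $\C^Y\otimes E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $j$ so that $\Delta=\det\rho_Y(\partial_jw)\neq0$, and fix a variable $t=t_{i,y}$. We claim that the exponents of $t$ in $\Delta$ lie in an interval of length at most $\ell_i(w)/2$.

For $v\in Y$, let $\mu_{v,\nu}$ be the unique nonzero entry in row $v$ of $\rho_Y(w_\nu)$. It is a monomial in the variables, and $\mu_{v,0}=\mu_{v,L}=1$ because $\rho_Y(w)={\rm I}$. The quotient $\mu_{v,\nu}/\mu_{v,\nu-1}$ is the nonzero entry in row $w_{\nu-1}^{-1}v$ of $\rho_Y(z_\nu)$. If $z_\nu=x_i^{\pm1}$, then $t$ appears in exactly one row of $\rho_Y(z_\nu)$, with exponent $\pm1$. Otherwise it does not appear in $\rho_Y(z_\nu)$.

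Consequently, as $\nu$ runs from $0$ to $L$, the exponent of $t$ in $\mu_{v,\nu}$ performs a closed walk on $\Z$ with some number $c_v$ of unit steps, and $\sum_vc_v=\ell_i(w)$. This walk stays in an interval $I_v$ of length at most $c_v/2$. By \eqref{fox}, all exponents of $t$ in row $v$ of $\rho_Y(\partial_jw)$ belong to $I_v$. Hence all exponents of $t$ in $\Delta$ belong to $\sum_vI_v$, which proves the claim.

After multiplication by a monomial, $\Delta$ is therefore a nonzero polynomial of degree less than $m$ in each variable. By induction on the number of variables, such a polynomial cannot vanish on all tuples of $m$th roots of unity. So there are integers $n_{i,y}$ and a primitive $m$th root of unity $\zeta$ such that $\Delta$ is nonzero at $t_{i,y}=\zeta^{n_{i,y}}$. Since $\Delta$ has integer coefficients, Galois conjugation gives the same conclusion for every primitive $m$th root of unity $\zeta$.

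Define $\theta$ by substituting $V^{n_{i,y}}$ for $t_{i,y}$ in $\rho_Y$. These matrices commute, so the substitution is a ring homomorphism, and (a) and (b) follow. If $\xi\neq0$ and $V\xi=\zeta\xi$, then $\theta$ acts on $\C^Y\otimes\xi$ as the specialization of $\rho_Y$ at $t_{i,y}=\zeta^{n_{i,y}}$. Taking a basis of $E$ that consists of eigenvectors, we obtain (c).
\end{proof}

\section{Main theorem}\label{s3}

The proof has two ingredients. The first is a criterion, in terms of the Weyl group, for a maximal torus to lie in the image of a word. The second is the existence of admissible sets, which will allow us to meet this criterion.

Let $G$ be a compact connected Lie group or a connected reductive algebraic group over an algebraically closed field. Let $T$ be a maximal torus, $\Lambda$ its lattice of cocharacters, and $W=N_G(T)/T$ the Weyl group. Then $T=\Lambda\otimes_\Z A$ as a $W$-module, where $A$ is the circle group or the multiplicative group of the field. In either case $A$ is divisible.

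A homomorphism $\theta\colon F\to W$ makes $T$ a $\Z[F]$-module, and we write $a\cdot h$ for the action of $a\in\Z[F]$ on $h\in T$. If $g_i\in N_G(T)$ represents $\theta(x_i)$, then
\begin{equation}\label{lin}
u(h_1g_1,\ldots,h_kg_k)=\Big(\prod_{i=1}^k(\partial_iu)\cdot h_i\Big)\,u(g_1,\ldots,g_k)
\end{equation}
for all $u\in F$ and $h_1,\ldots,h_k\in T$. Indeed, this is immediate for $u=x_i^{\pm1}$, and it passes to products by the rule $\partial_i(uv)=\partial_iu+u\,\partial_iv$. The following is a version of Got\^o's argument; compare \cite{ET,ST}.

\begin{lemma}\label{torus}
Let $\theta\colon F\to W$ be a homomorphism with $\theta(w)=1$. If the images of the operators $\theta(\partial_1w),\ldots,\theta(\partial_kw)$ span $\Lambda\otimes\Q$, then $w(G)$ contains every maximal torus of $G$.
\end{lemma}

\begin{proof}
The sublattice $\Lambda_0=\sum_i\theta(\partial_iw)\Lambda$ has finite index in $\Lambda$. The cokernel of the homomorphism
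\[
T^k\to T,\qquad (h_1,\ldots,h_k)\mapsto\prod_{i=1}^k(\partial_iw)\cdot h_i,
\]
is $(\Lambda/\Lambda_0)\otimes A$, which is trivial because $A$ is divisible. Moreover, $w(g_1,\ldots,g_k)\in T$ because $\theta(w)=1$. Hence \eqref{lin} gives $T\subseteq w(G)$. Finally, $w(G)$ is invariant under conjugation, and all maximal tori are conjugate.
\end{proof}

We turn to the induction. Let $K$ be a normal subgroup of $F$. Call a representation $\pi\colon F\to\GL_N(\C)$ \emph{$K$-diagonal} if $\pi(F)$ consists of monomial matrices and $\pi(K)$ consists of diagonal matrices. Such a representation is trivial on $K'$, and a tensor product of $K$-diagonal representations is $K$-diagonal.

\begin{lemma}\label{key}
Let $F=K_0\supseteq K_1\supseteq\ldots\supseteq K_r=K$ be normal subgroups of finite index in $F$ such that $K_j'\subseteq K_{j+1}$ for all $j<r$. If $a\in\Z[F]$ has nonzero image in $\Z[F/K']$, then $\pi(a)$ is invertible for some $K$-diagonal representation $\pi$.
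\end{lemma}

\begin{proof}
For $K$-diagonal $\pi$, the matrix $\pi(a)$ depends only on the image of $a$ in $\Z[F/K']$. We may thus assume that
\[
a=\sum_{u\in S}c_uu,
\]
where $S\neq\emptyset$, all $c_u$ are nonzero, and the elements of $S$ are pairwise incongruent modulo $K'$. Multiplying $a$ by an element of $F$, we may also assume that $1\in S$. The argument is an induction on $|S|$. For $|S|=1$ the trivial representation will do.

Suppose that $|S|>1$. Let $j\leq r$ be the largest index with $S\subseteq K_j$, and put $H=K_j$. Then $S\not\subseteq H'$. For $j<r$ this follows from $H'\subseteq K_{j+1}$, and for $j=r$ from the incongruence of the elements of $S$. The group $H$ is free of finite rank, so $H/H'$ is free abelian of finite rank. Hence some homomorphism $\varphi\colon H\to\Z$ does not vanish on all of $S$. As $\varphi(1)=0$, it is not constant on $S$. Let $D$ be its maximum on $S$ and let
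\[
b=\sum_{u\in S,\ \varphi(u)=D}c_uu .
\]
This element has fewer terms than $a$. The induction hypothesis yields a $K$-diagonal representation $\sigma$ of $F$, say of degree $N$, such that $\sigma(b)$ is invertible.

On the algebraic torus $\widehat H=\Hom(H,\C^\times)$, consider the Laurent polynomial
\[
f(\chi)=\det\Big(\sum_{u\in S}c_u\chi(u)\sigma(u)\Big).
\]
Its restriction to the characters $u\mapsto z^{\varphi(u)}$ is a Laurent polynomial in $z$ in which $z^{DN}$ has coefficient $\det\sigma(b)\neq0$. Therefore $f\neq0$.

Let $v_1,\ldots,v_q$ represent the cosets of $H$ in $F$. For $\chi\in\widehat H$, define $\chi_i\in\widehat H$ by $\chi_i(u)=\chi(v_i^{-1}uv_i)$. Each map $\chi\mapsto\chi_i$ is an automorphism of the torus $\widehat H$. Thus $\prod_if(\chi_i)$ is a product of nonzero Laurent polynomials in $\chi$, and we can fix a $\chi$ at which it does not vanish.

Let $\tau$ be the representation of $F$ induced from $\chi$. It consists of monomial matrices, and
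\[
\tau(u)=\diag(\chi_1(u),\ldots,\chi_q(u))\qquad\text{for all }u\in H.
\]
Since $K\subseteq H$, both $\tau$ and $\pi=\tau\otimes\sigma$ are $K$-diagonal. Since $S\subseteq H$, the matrix $\pi(a)$ is block diagonal with blocks
\[
\sum_{u\in S}c_u\chi_i(u)\sigma(u),\qquad i=1,\ldots,q.
\]
Hence $\det\pi(a)=\prod_if(\chi_i)\neq0$.
\end{proof}

Applied to a Fox derivative, this lemma produces admissible sets for words of arbitrary depth in the derived series.

\begin{lemma}\label{exist}
Let $1\neq w\in F'$ and let $p$ be a prime. Then $w$ has an admissible set whose cardinality is a power of $p$.
\end{lemma}

\begin{proof}
Put $K_0=F$, and let $K_{j+1}$ be generated by $K_j'$ and the $p$th powers of the elements of $K_j$. Each $K_j$ is normal of $p$-power index in $F$. Any homomorphism from $F$ to a finite $p$-group is trivial on some $K_j$. As free groups are residually finite $p$-groups \cite[6.1.9]{Ro}, the $K_j$ intersect trivially. Since $w\in K_0'$, there is thus a largest $r$ with $w\in K_r'$. Write $K=K_r$.

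We have $w\in K'\subseteq K_{r+1}$ and $w\notin K_{r+1}'$. By Lemma \ref{magnus}, some derivative $\partial_jw$ has nonzero image in $\Z[F/K_{r+1}]$, and hence also in $\Z[F/K']$. Lemma \ref{key} gives a $K$-diagonal representation $\pi$ such that $\pi(\partial_jw)$ is invertible.

Let $Y$ be an orbit of $F$ on the set of coordinate lines of $\pi$. The subgroup $K$ acts trivially on $Y$, so $|Y|$ divides $[F:K]$ and is a power of $p$. For the same reason $\rho_Y(K)$ consists of diagonal matrices, and $w\in K'$ implies $\rho_Y(w)={\rm I}$. The lines in $Y$ span a subrepresentation of $\pi$. It is a specialization of $\rho_Y$, and $\partial_jw$ acts invertibly on it. Therefore $\det\rho_Y(\partial_jw)\neq0$.
\end{proof}

It remains to assemble these pieces in the Weyl groups of types $B$, $C$, and $D$.

\begin{theorem}\label{mt}
Let $1\neq w\in F'$ and let $m$ be the largest power of $2$ not exceeding $\ell(w)$. There is an $n_0$, depending only on $w$, with the following property. Let $G$ be a compact simple Lie group, or a simple algebraic group over an algebraically closed field, of rank $n\geq n_0$. Assume that
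\begin{enumerate}
\item[(i)] $G$ is of type $B_n$ or $C_n$ and $m/2$ divides $n$, or
\item[(ii)] $G$ is of type $D_n$ and $m$ divides $n$.
\end{enumerate}
Then $w(G)$ contains every maximal torus of $G$. In other words, $w(G)=G$ in the compact case, and $w(G)$ contains all semisimple elements in the algebraic case.
\end{theorem}

\begin{proof}
Note that $m\geq2$ and $m>\ell(w)/2$. Put $q=m/2$ and, using matrix units, define the signed cyclic shift
\[
V=\sum_{i=1}^{q-1}e_{i,i+1}-e_{q,1}\in\GL_q(\Z).
\]
Then $V^q=-{\rm I}$. Since $m$ is a power of $2$, all eigenvalues of $V$ are primitive $m$th roots of unity. The space $E$ of Lemma \ref{subst} is therefore all of $\C^q$.

By Lemma \ref{exist}, there are admissible sets for $w$ whose cardinalities $N_2$ and $N_3$ are powers of $2$ and $3$, respectively. For $p=2,3$, Lemma \ref{subst} gives a homomorphism
\[
\theta_p\colon F\to\GL_{qN_p}(\Z)
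\]
such that $\theta_p(w)={\rm I}$ and one of the matrices $\theta_p(\partial_jw)$ has nonzero determinant. By part (a) of that lemma, $\theta_p$ takes values in signed permutation matrices.

Set $n_0=mN_2N_3$. As $N_2$ and $N_3$ are coprime, every integer that is at least $N_2N_3$ has the form $\alpha N_2+\beta N_3$ with integers $\alpha,\beta\geq0$. In case (i), write $n/q$ in this form and let
\[
\theta=\theta_2^{\oplus\alpha}\oplus\theta_3^{\oplus\beta}.
\]
In case (ii), write $n/m$ in this form and let
\[
\theta=\theta_2^{\oplus2\alpha}\oplus\theta_3^{\oplus2\beta}.
\]
In both cases $\theta$ is a representation by signed permutation matrices of size $n$. In case (ii), each of these matrices has an even number of entries equal to $-1$.

In a suitable basis of $\Lambda\otimes\Q$, the Weyl group of type $B_n$ or $C_n$ consists of all signed permutation matrices, and that of type $D_n$ consists of those with an even number of entries equal to $-1$ (see \cite[Plates II--IV]{Bo}). So $\theta$ may be regarded as a homomorphism $F\to W$, and $\theta(w)=1$. On each of the above summands of $\theta$, one of the operators $\theta(\partial_jw)$ is invertible. Their images therefore span $\Lambda\otimes\Q$, and Lemma \ref{torus} completes the proof.
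\end{proof}

Theorem \ref{t1} follows. For $w\in F'$, the number $m$ divides $M$. For $w\notin F'$, some variable has a nonzero exponent sum $e$; we substitute the identity for all other variables and extract an $e$th root in a maximal torus.

The same construction with an unsigned shift gives the unitary result.

\begin{proof}[Proof of Theorem \ref{t2}]
The assertions about $\SO(\infty)$ and $\Sp(\infty)$ follow from Theorem \ref{t1}, and the one about $\SU(\infty)$ follows from the inclusion $\SU(d)\subseteq w(\SU(s))$. In proving this inclusion we may assume that $w\in F'$, since otherwise $s=d$ works.

Take an admissible set $Y$ for $w$ and a prime $q>\max\{d,\ell(w)/2\}$. Apply Lemma \ref{subst} with $m=q$ and with $V$ the permutation matrix of a $q$-cycle. Then $E$ is the space of vectors in $\C^q$ whose coordinates sum to zero, and $\theta$ takes values in permutation matrices of size $s=q|Y|$. Let $j$ be the index given by the lemma.

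It suffices to treat a diagonal matrix $g\in\SU(d)$. We can write
\[
g\oplus{\rm I}_{s-d}=\diag(e^{\sqrt{-1}\,\eta_1},\ldots,e^{\sqrt{-1}\,\eta_s}),
\]
where $\eta$ is a real vector with $\eta_1+\ldots+\eta_d=0$ and $\eta_{d+1}=\ldots=\eta_s=0$. Since $d<q$, the vector $\eta$ lies in $\C^Y\otimes E$. By Lemma \ref{subst}(c), we have $\theta(\partial_jw)\xi=\eta$ for some vector $\xi$. Passing to its real part, we may assume that $\xi$ is real.

Now use \eqref{lin} in $\U(s)$ with $g_i=\theta(x_i)$ for all $i$, with
\[
h_j=\diag(e^{\sqrt{-1}\,\xi_1},\ldots,e^{\sqrt{-1}\,\xi_s}),
\]
and with $h_i={\rm I}$ for $i\neq j$. As $w(g_1,\ldots,g_k)=\theta(w)={\rm I}$, we obtain
\[
w(h_1g_1,\ldots,h_kg_k)=g\oplus{\rm I}_{s-d}.
\]
Because $w\in F'$, multiplying the arguments by scalars does not change this value. Hence the arguments can be chosen in $\SU(s)$.
\end{proof}

\end{document}
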